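\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Rpp}{\R_{++}}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\1}{\mathbf 1}
\newcommand{\PosSLP}{\mathrm{PosSLP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title[Exact Complexity of Geometric Programming]{Exact Complexity of Geometric Programming and application to Second-Order Cone Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{90C25, 90C60, 68Q25, 14T90}
\keywords{Geometric programming, second-order cone programming, PosSLP, tropical convexity, cutting-plane methods}

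\begin{abstract}
We show that the feasibility problem in geometric programming is polynomial-time equivalent to PosSLP, the problem of deciding the sign of an integer given by a straight-line program. The same holds for second-order cone programming. No coerciveness or strict feasibility is assumed. More precisely, both kinds of programs can be solved within $\varepsilon$ on a ball of radius $M$, by a number of arithmetic operations that is polynomial in the input size and in $\log\log(M/\varepsilon)$. This is deduced from a general cutting-plane method, whose cost is polynomial in the dimension and in the double logarithm of the range of the variables. Its main ingredient is a polynomial time algorithm for searching a hidden vector when each query excludes a single tropical sector. In particular, one can find in polynomial time a point of a tropical convex body given by a separation oracle.
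\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of the main results}
Consider the convex function
\begin{equation}\label{deff}
f(x)=\max_{j\in[m]}f_j(x),\qquad f_j(x)=\log\sum_{a\in\cA_j}f_{a,j}\exp(a^\top x),\qquad x\in\R^n .
\end{equation}
Here $[m]=\{1,\dots,m\}$, the sets $\cA_j\subset\Q^n$ are finite and nonempty, and the $f_{a,j}$ are positive rationals. All the data, including the exponents, are written in binary, with total length $\langle f\rangle$. The \emph{feasibility problem in geometric programming} asks whether $f(x)\le0$ for some $x$.

Friedland and Gaubert \cite{FG} showed that a coercive $f$ can be minimized within $\varepsilon$ in time polynomial in $\langle f\rangle$ and $|\log\varepsilon|$. They also showed that this does not decide feasibility, because the minimum can be positive and doubly exponentially small. They left open the complexity of feasibility and of constrained optimization.

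The known lower bound involves $\PosSLP$ \cite{ABKM}: given a straight-line program computing an integer from $1$ with the operations $+,-,\times$, decide whether this integer is positive. Feasibility in geometric programming is $\PosSLP$-hard, by work of Etessami, Stewart and Yannakakis; see \cite{EY,ESY} and \cite[\S1.4]{FG}. We prove the matching upper bound. We do the same for \emph{second-order cone programming}, in which $f$ is replaced by
\begin{equation}\label{defphi}
\varphi(x)=\max_{j\in[m]}\big(\|A_jx+b_j\|-c_j^\top x-d_j\big),
\end{equation}
the norm being Euclidean.

\begin{theorem}[Exact feasibility]\label{th-main}
The feasibility problems in geometric programming and in second-order cone programming, with rational data, are polynomial-time Turing equivalent to $\PosSLP$. In particular, each of them is in $\mathrm P$ if and only if $\PosSLP$ is.
\end{theorem}

By an \emph{arithmetic operation} we mean an exact addition, subtraction, multiplication, division or comparison. All our algorithms are deterministic and use only rational constants. Theorem~\ref{th-main} follows from the next result, which provides exponentially many correct digits in polynomially many operations.

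\begin{theorem}[Doubly logarithmic complexity]\label{th-approx}
Let $R,P\ge2$ be integers.
\begin{enumerate}[label=(\alph*)]
\item Let $f_{\min}$ be the minimum of $f$ on $[-R,R]^n$. In $(\langle f\rangle+\log R+\log P)^{O(1)}$ arithmetic operations, one can compute $x\in[-R,R]^n$ and $t>0$ such that $f(x)$ and $\log t$ are within $2^{-P}$ of $f_{\min}$.
\item Let $\varphi$ be given by $s$ real numbers of modulus at most $2^R$. In $(s+\log R+\log P)^{O(1)}$ arithmetic operations, one can compute a $2^{-P}$-minimizer of $\varphi$ on $[-2^R,2^R]^n$.
\end{enumerate}
\end{theorem}

The ellipsoid method would need a number of steps polynomial in $R$ and $P$. We replace it by a cutting-plane method working in logarithmic scale. Let $z^\star\in\Rpp^n$ be unknown, and let $0<\varrho<1$. A \emph{$\varrho$-deep cut} at $z\in\Rpp^n$ is an affine function $\alpha(\zeta)=\alpha_0+\sum_{i\in[n]}\alpha_i\zeta_i$ such that
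\begin{equation}\label{deepcut}
\alpha(z^\star)\ge0,\qquad \alpha(z)<-\varrho\sum_{i\in[n]}|\alpha_i|z_i .
\end{equation}
In the next two statements, an oracle may \emph{accept} a query, which ends the search.

\begin{theorem}[Cutting planes in logarithmic scale]\label{th-cut}
Let $R\ge2$ be an integer and $z^\star\in[2^{-R},2^R]^n$. Suppose that an oracle, given $z\in\Rpp^n$, either accepts or returns a $\varrho$-deep cut at $z$. Then an accepted query can be found with $(n\varrho^{-1}\log R)^{O(1)}$ queries and arithmetic operations.
\end{theorem}

This rests on the following result, whose proof is the main technical part of the paper.

\begin{theorem}[Sector search]\label{th-sector}
Let $n,R\ge2$ be integers and let $x^\star\in[0,R]^n$ be unknown. Suppose that an oracle, given a rational $x\in[0,R+2]^n$, either accepts or returns an index $i$, called the \emph{label}, such that
\begin{equation}\label{label}
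x^\star_i-x_i+1\le\max_{j\in[n]}(x^\star_j-x_j).
\end{equation}
Then an accepted query can be found with $n^{O(1)}\log R$ queries and $(n\log R)^{O(1)}$ bit operations.
\end{theorem}

The exponents in these bounds are very large absolute constants. We make no practical claim.

\subsection{Motivation from tropical convexity}
In logarithmic coordinates, a half-space becomes, up to a bounded error, a tropical half-space
\[
\{\xi\in\R^n\mid \max_{i\in I}(\xi_i+\alpha_i)\le\max_{j\in J}(\xi_j+\alpha_j)\}.
\]
Suppose that $x$ violates this inequality, and let $i$ attain the maximum on the left at $x$. Then $\xi_i-x_i<\max_j(\xi_j-x_j)$ for every $\xi$ in the half-space. Thus the half-space misses one of the $n$ sectors of the tropical hyperplane with apex $x$. Applying this to the point obtained by adding $1$ to the $i$th entry of $x^\star$ gives \eqref{label}. So Theorem~\ref{th-sector} yields a tropical counterpart of the reduction from feasibility to separation \cite{GLS}.

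\begin{corollary}
Let $\mathcal P\subset\R^n$ contain a cube $x^\star+[0,1]^n$ with $x^\star\in[0,R]^n$. Suppose that an oracle either asserts that $x\in\mathcal P$, or returns a tropical half-space containing $\mathcal P$ and not $x$. Then a point of $\mathcal P$ can be found in oracle time polynomial in $n$ and $\log R$.
\end{corollary}

\subsection{Applications}
(a) The constrained problem raised in \cite[\S1.3]{FG} needs no condition number once a $\PosSLP$ oracle is available.

\begin{corollary}\label{cor-opt}
Let $f_0,\dots,f_m$ be as in \eqref{deff}, and let $v=\inf\{f_0(x)\mid f_j(x)\le0,\ j\in[m]\}$. With a $\PosSLP$ oracle, one can decide whether $v=\pm\infty$, and otherwise approximate $v$ within $\varepsilon$, in time polynomial in the input size and $|\log\varepsilon|$.
\end{corollary}

\noindent(b) Let a convex set be given by a separation oracle, and suppose that it contains a box $\prod_i[(1-\varrho)z_i^\star,(1+\varrho)z_i^\star]$ with $z^\star\in[1/M,M]^n$. If $\alpha$ is nonnegative on this set and $\alpha(z)<0$, then $\alpha(\zeta)-\varrho\sum_i|\alpha_i|\zeta_i$ is a $\varrho$-deep cut. Hence a point of the set is found in a number of operations polynomial in $n$, $1/\varrho$ and $\log\log M$.

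\subsection{Related works}
Algorithms for geometric programming with a polynomial dependence on $|\log\varepsilon|$ are given in \cite{NN,SV,BLNW,FG}. The $\PosSLP$-hardness of second-order cone feasibility comes from the reduction of Tarasov and Vyalyi \cite{TV}, whose semidefinite constraints have blocks of size at most two. Both feasibility problems lie in the existential theory of the reals, which Meiburg \cite{Mei} recently placed in the counting hierarchy. To our knowledge, neither was known to be in $\mathrm P^{\PosSLP}$.

The closest work is the strongly polynomial algorithm for linear programming of OpenAI \cite{OAI}, which followed the quasipolynomial fixed point algorithm of Soleymani and Farina \cite{SF}. Its core is a price search; we rely on the accounts in \cite{LXF,Com}, see also \cite{Fea}. That search receives at each query a sign for \emph{every} coordinate, the signs being correct where the error is maximal. For nonlinear constraints we obtain only the single label \eqref{label}. Theorem~\ref{th-sector} shows that this is enough.

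Several ideas of our proof come from \cite{OAI}: prices are set by a market of experts, each guessing a bounded number of coordinates; a hidden distribution is boosted on its top quantile along $O(\log n)$ levels; thresholds are recorded by pivots, with a reserve for future pivots; and the query is a median. Three ingredients are new, and deal with the sparse feedback. The prices make violations geometrically rarer from one level to the next. A system of quotas makes every label profitable on a quarter of the levels. Finally, the hidden distributions are tracked at a cost proportional to their variation. We use no theorem of \cite{OAI} as a black box.

We also use the regret bound for online gradient descent \cite{Zin}, and a proximal regularization in the sense of \cite{Roc}. Our conic approximation of the logarithm is based on its classical computation by the arithmetic-geometric mean \cite{Bre,BB}. Conic approximations of the logarithm, and of this mean, were considered in \cite{FSP}.

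\subsection{Short summary of the rest of the paper}
Section~\ref{sec:hidden} associates measures with the unknown vector, and turns each label into a linear inequality on these measures. Section~\ref{sec:algo} describes the search, and Section~\ref{sec:analysis} proves Theorem~\ref{th-sector}. Section~\ref{sec:cut} deduces Theorem~\ref{th-cut}. Section~\ref{sec:local} computes deep cuts for quadratic-over-linear constraints by Newton's method. Theorems~\ref{th-approx} and~\ref{th-main} are proved in Sections~\ref{sec:approx} and~\ref{sec:exact}.

\section{Experts and hidden measures}\label{sec:hidden}
The notation introduced here is local to Sections~\ref{sec:hidden}--\ref{sec:analysis}. Let $D$ be the least odd integer with $2^D>n^2$. Any constant raised to the power $D$ is polynomial in $n$. We fix absolute constants in the following order. Set $K=12^4$ and
\[
\kappa_0=15k(29/30)^{k-1},\qquad \kappa_d=15k\,2^d\quad(d\ge1).
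\]
Choose an integer $k\ge2$ large enough, and then a power of two $\beta\le1/240$ small enough, so that
\begin{equation}\label{const1}
12K\sum_{d\ge0}\kappa_d(\beta K)^d\le\tfrac12 .
\end{equation}
Set $\sigma=\beta/2$ and $C=\max(12K,\,30\cdot16^{k+1}\sigma^{-21})$. Choose a power of two $\eta$ so small that
\begin{equation}\label{const2}
3C\sum_{d\ge1}d\,(\eta C^2/\beta)^d\le\tfrac1{128},\qquad r:=\eta^{-2}\ge2K .
\end{equation}
For a signed measure $\nu$, we write $\|\nu\|$ for its total variation norm and $\ip\nu g=\int g\,d\nu$.

\subsection{Experts}
Fix \emph{price vectors} $y^0,\dots,y^{D-1}\in\R^n$, indexed by \emph{levels}, and let $x$ be their coordinatewise median. An \emph{item} is a pair $(j,b)\in[n]\times[0,R+1]$. Its \emph{coordinate} is $j$, and its \emph{surplus} at level $\ell$ is $s_\ell(j,b)=b-y_j^\ell$.

An \emph{expert} is a tuple $(\iota_1,\dots,\iota_k,\pi,h)$. Here the \emph{samples} $\iota_q$ and the \emph{pivot} $\pi$ are items, and $h\in\{-1,0,\dots,D-1\}$. Its \emph{threshold} is $\tau(\pi,h)=\max(0,s_h(\pi))$ if $h\ge0$, and $\tau(\pi,-1)=0$. Define
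\[
V_\ell=\{\text{experts with } h<\ell\text{ and }\max_q s_\ell(\iota_q)>\tau(\pi,h)\}.
\]
Let $A_{\ell,i}$ be the subset of $V_\ell$ where the sample of maximal surplus has coordinate $i$. Let $U_{\ell,i}$ be the subset of $V_\ell$ where $\iota_1$ has coordinate $i$. All our measures on experts have densities, so we ignore ties. Both families $(A_{\ell,i})_i$ and $(U_{\ell,i})_i$ partition $V_\ell$, and they depend only on $y^0,\dots,y^\ell$.

\subsection{A random process}
The following process depends on $x^\star$, and is used only in the analysis. Its state at level $\ell$ consists of a probability measure $m_\ell$ on items, a pair $(\pi_\ell,h_\ell)$, and an integer \emph{counter} $c_\ell\ge1$. We put $\tau_\ell=\tau(\pi_\ell,h_\ell)$, and denote by $m_\ell(i)$ the mass of the items with coordinate $i$.

Under $m_0$, the coordinate $j$ is uniform in $[n]$, and $b$ is uniform in $[x_j^\star,x_j^\star+1]$. We draw $\pi_0$ from $m_0$, and set $h_0=-1$, $c_0=D$. Call the level $\ell$ \emph{heavy} if $m_\ell\{s_\ell>\tau_\ell\}\ge1/15$. There are three cases.
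\begin{enumerate}[label=(\roman*)]
\item The level is not heavy. Set $S_\ell=\{s_\ell>\tau_\ell\}$ and $c_{\ell+1}=c_\ell+1$.
\item The level is heavy and $c_\ell>20$. Set $S_\ell=\emptyset$ and $c_{\ell+1}=c_\ell-20$.
\item The level is heavy and $c_\ell\le20$. Let $S_\ell\supset S'_\ell$ be upper level sets of $s_\ell$ of $m_\ell$-masses $1/15$ and $1/30$. Draw $\pi_{\ell+1}$ from $m_\ell$ conditioned on $S_\ell\setminus S_\ell'$, and set $h_{\ell+1}=\ell$, $c_{\ell+1}=c_\ell$.
\end{enumerate}
In the first two cases, the pair $(\pi_\ell,h_\ell)$ is unchanged. In all cases,
\[
m_{\ell+1}=\frac{1+15\cdot1_{S_\ell}}{1+15\,m_\ell(S_\ell)}\;m_\ell .
\]
Thus $m_\ell/2\le m_{\ell+1}\le16m_\ell$, and $0=\tau_0\le\dots\le\tau_D$ almost surely.

\begin{lemma}\label{majority}
Almost surely, $\max_j(x_j^\star-x_j)\le\tau_D$.
\end{lemma}
\begin{proof}
As the counter stays positive, case (ii) occurs at most $D/10$ times. Suppose that $x_j^\star-x_j>\tau_D$. At least $D/2$ levels satisfy $y_j^\ell\le x_j$. At each of them, except in case (ii), the set $S_\ell$ contains almost every item with coordinate $j$. Hence $m_D(j)\ge n^{-1}16^{0.4D}2^{-D}>1$, a contradiction.
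\end{proof}

For $0\le\ell<D$, define a measure on experts by
\begin{equation}\label{defnu}
\nu_\ell=\E\Big[m_\ell^{\otimes k}\otimes\delta_{(\pi_\ell,h_\ell)}+\sum_{h=\ell}^{D-1}\sigma^{c_\ell+h-\ell}\,m_\ell^{\otimes(k+1)}\otimes\delta_h\Big].
\end{equation}
It depends only on $x^\star$ and $y^0,\dots,y^{\ell-1}$. We call the sum over $h$ the \emph{reserve}; it gives no mass to $V_\ell$. Set
\[
v_\ell=\nu_\ell(V_\ell),\qquad\Delta_\ell=\|\nu_{\ell+1}-\nu_\ell\| .
\]
Let $\chi_\ell$ be the indicator of the event that $\ell$ is heavy. Looking at the first two samples, we get
\begin{equation}\label{visible}
v_\ell\ge\E\, m_\ell\{s_\ell>\tau_\ell\}\ge\tfrac1{15}\E\chi_\ell,\qquad \nu_\ell(U_{\ell,i})\ge\tfrac1{15}\E[m_\ell(i)\chi_\ell].
\end{equation}
The role of the counter is to make both estimates of the next lemma hold together.

\begin{lemma}\label{stable}
For $\ell\le D-2$, we have $\nu_{\ell+1}\le C\nu_\ell$ and
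$\Delta_\ell\le C\big(\sigma^{D+\ell}+\sum_{j\le\ell}\sigma^{\ell-j}v_j\big)$.
\end{lemma}
\begin{proof}
Condition on the state at level $\ell$, which determines $m_{\ell+1}$ and $c_{\ell+1}$. On experts with $h<\ell$, the measure grows by a factor at most $16^k$. On those with $h>\ell$, the factor is at most $16^{k+1}\sigma^{-21}$. Experts with $h=\ell$ keep a positive mass only in case (iii). Then the law of $\pi_{\ell+1}$ is at most $30m_\ell$, and $\sigma^{c_\ell}\ge\sigma^{20}$, so the factor is at most $30\cdot16^k\sigma^{-20}$. This proves the first claim.

In case (i), we have $\|m_{\ell+1}-m_\ell\|\le30\,m_\ell(S_\ell)$. So the first term of \eqref{defnu} changes by at most $30k\,m_\ell\{s_\ell>\tau_\ell\}$. This bound also holds at a heavy level, where it exceeds $2$. Its expectation is at most $30kv_\ell$. The reserves at levels $\ell$ and $\ell+1$ have total mass at most $4\sigma^{c_\ell-20}$. If no level before $\ell$ is heavy, then $c_\ell=D+\ell$. If $j$ is the last such level, then $c_\ell\ge\ell-j$. By \eqref{visible},
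\[
\E\sigma^{c_\ell}\le\sigma^{D+\ell}+15\sum_{j<\ell}\sigma^{\ell-j}v_j ,
\]
and the second claim follows.
\end{proof}

\begin{lemma}\label{valid}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $x$ has a negative entry, then $\sum_\ell v_\ell\ge1/15$.
\item If $i$ satisfies \eqref{label} and $y_i^\ell\ge x_i$, then
$\nu_\ell(A_{\ell,i})\le\sum_{\ell'=\ell}^{D-1}\kappa_{\ell'-\ell}\,\nu_{\ell'}(U_{\ell',i})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Lemma~\ref{majority} gives $\tau_D>0$. So some level is heavy, and we apply \eqref{visible}.

(b) By \eqref{label} and Lemma~\ref{majority}, every item with coordinate $i$ in the support of $m_\ell$ satisfies $s_\ell\le\tau_D$. Fix a trajectory of the process. Let $p$ be the probability that $k$ independent samples from $m_\ell$, together with $(\pi_\ell,h_\ell)$, form an expert of $A_{\ell,i}$. Then $\nu_\ell(A_{\ell,i})=\E p$.

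If some level $\ell'>\ell$ is heavy, then $p\le km_\ell(i)\le k2^{\ell'-\ell}m_{\ell'}(i)$. Otherwise $\tau_D=\tau_{\ell+1}$, so $p=0$ unless case (iii) occurs at level $\ell$. In that case, a sample with coordinate $i$ is maximal only if all the others avoid $S'_\ell$, so $p\le km_\ell(i)(29/30)^{k-1}$. Altogether,
$p\le\frac1{15}\sum_{\ell'\ge\ell}\kappa_{\ell'-\ell}\,m_{\ell'}(i)\chi_{\ell'}$.
Take expectations and use \eqref{visible}.
\end{proof}

\section{The search algorithm}\label{sec:algo}
The algorithm maintains a positive measure $w$ on experts, which is its estimate of $\nu_0$. Initially, $w$ is the uniform probability measure. The algorithm runs in \emph{passes}. Each pass combines the inequalities of Lemma~\ref{valid} into a function $H$ separating $w$ from $\nu_0$, and ends with an update of $w$.

\subsection{Description of a pass}
A pass has $r^{D-1}$ \emph{rounds}. For each level $\ell$, we divide them into consecutive \emph{$\ell$-blocks} of $N_\ell=r^{D-1-\ell}$ rounds. Objects indexed by $\ell$ are constant on $\ell$-blocks, and $\Av$ denotes the average over all the rounds of the pass. Set $B_\ell=\beta^{D+\ell}$.

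For every $j<\ell$, we keep a function $\phi_{\ell,j}$ on experts, with values in $[0,C]$. It estimates the density of $\nu_{j+1}$ with respect to $\nu_j$, and is reset to $1$ at the start of each $j$-block.

\smallskip\noindent\emph{Start of an $\ell$-block.} When several blocks start together, we treat them by increasing $\ell$.
\begin{enumerate}[label=(\arabic*)]
\item Set $\rho_\ell=\prod_{j<\ell}\phi_{\ell,j}$ and $w_\ell=\rho_\ell w$.
\item Define the \emph{quotas} $\omega_\ell(i)$ as follows. Set $\omega_0(i)=2^{-D}$. For $\ell\ge1$, let $\omega_\ell(i)$ be the least power of two such that
\begin{equation}\label{quota}
6\,\omega_\ell(i)\ge\omega_{\ell-1}(i)+\frac{w_{\ell-1}(U_{\ell-1,i})}{2B_{\ell-1}}+\frac{q_{\ell-1}(i)}{N_{\ell-1}} .
\end{equation}
Here $q_{\ell-1}(i)$ is the number of earlier rounds with label $i$ in the current $(\ell-1)$-block.
\item Choose $y^\ell\in[-1,R+2]^n$ such that, for every $i$,
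\begin{equation}\label{prices}
w_\ell(A_{\ell,i})\le2B_\ell\omega_\ell(i),\qquad\text{and}\qquad w_\ell(A_{\ell,i})\ge B_\ell\omega_\ell(i)\ \text{ if }y_i^\ell\ge0 .
\end{equation}
\end{enumerate}
We show in Subsection~\ref{subsec:impl} that such prices exist and can be computed. By induction, $\sum_i\omega_\ell(i)\le1$ and $w_\ell(V_\ell)\le2B_\ell$. Indeed, each of the three terms on the right of \eqref{quota} sums over $i$ to at most $1$, and the rounding costs a factor at most $2$. We put $\omega_D(i)=1$.

\smallskip\noindent\emph{A round.} Let $x$ be the median of the current prices. If $x$ has a negative entry, the round is \emph{skipped}. Otherwise we query $x$, and stop if it is accepted. If the label is $i$, we call a level $\ell<D$ \emph{good} when $y_i^\ell\ge x_i$ and
\begin{equation}\label{calm}
\omega_{\ell'}(i)\le K^{\ell'-\ell}\omega_\ell(i)\qquad\text{for }\ell<\ell'\le D .
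\end{equation}
For each good level $\ell$, we record the functions
\[
g_{\ell,\ell}=\frac{\kappa_01_{U_{\ell,i}}-1_{A_{\ell,i}}}{B_\ell\omega_\ell(i)},\qquad
g_{\ell,\ell'}=\frac{\kappa_{\ell'-\ell}1_{U_{\ell',i}}}{B_\ell\omega_\ell(i)}\quad(\ell<\ell'<D).
\]

\noindent\emph{End of an $\ell$-block.} Form the function
\begin{equation}\label{defG}
G_\ell=\frac1{64}1_{V_\ell}+\frac{B_\ell}{N_\ell}\sum_{\text{rounds of the block}}\ \sum_{j\le\ell\text{ good}}g_{j,\ell}.
\end{equation}
Simultaneously for all $j<\ell$, replace $\phi_{\ell,j}$ by the pointwise projection on $[0,C]$ of
\begin{equation}\label{ogd}
\phi_{\ell,j}+\eta^{\ell-j}\psi_{\ell,j},\qquad\text{where }\psi_{\ell,j}=G_\ell\prod_{j<j'<\ell}\phi_{\ell,j'} .
\end{equation}

\noindent\emph{End of the pass.} Set
\[
H=\sum_{\ell=0}^{D-1}\frac{\Av(\rho_\ell G_\ell)}{B_\ell},\qquad \Lambda=12KD\,C^D\beta^{-2D},
\]
and replace $w$ by $\big(1+H/(64\Lambda^2)\big)w$.

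\subsection{Every label is profitable}
\begin{lemma}\label{good}
Every round with a label has at least $D/4$ good levels.
\end{lemma}
\begin{proof}
The sequence $6^\ell\omega_\ell(i)$, $0\le\ell\le D$, is nondecreasing, and it grows in total by the factor $12^D$. Take the least $\ell$ violating \eqref{calm}, together with a witness $\ell'$, and repeat from $\ell'$. This covers the violating levels by disjoint intervals $[\ell,\ell')$. On each interval the sequence grows by a factor at least $K^{\ell'-\ell}$. As $K=12^4$, their total length is at most $D/4$. On the other hand, at least $D/2$ levels satisfy $y_i^\ell\ge x_i$.
\end{proof}

\begin{lemma}\label{bets}
For every good level $\ell$ of a round,
\begin{equation}\label{betineq}
\sum_{\ell'\ge\ell}\ip{\nu_{\ell'}}{g_{\ell,\ell'}}\ge0,\qquad
\sum_{\ell'\ge\ell}\ip{w_{\ell'}}{g_{\ell,\ell'}}\le-\tfrac12 .
\end{equation}
Moreover, $|G_\ell|\le12K\cdot1_{V_\ell}$ in every block, and so $|H|\le\Lambda$.
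\end{lemma}
\begin{proof}
The first inequality is Lemma~\ref{valid}(b). Write $d=\ell'-\ell$. By \eqref{quota} and \eqref{calm},
\[
w_{\ell'}(U_{\ell',i})\le12B_{\ell'}\omega_{\ell'+1}(i)\le12K(\beta K)^dB_\ell\omega_\ell(i).
\]
Since $y_i^\ell\ge x_i\ge0$, we also have $w_\ell(A_{\ell,i})\ge B_\ell\omega_\ell(i)$. The second inequality now follows from \eqref{const1}.

Fix an $\ell'$-block, an index $i$ and a level $\ell\le\ell'$. We count the rounds of this block in which the label is $i$ and $\ell$ is good. Consider the quotas in force at the last such round. The rounds with label $i$ up to that one, inclusive, number
\[
1+\sum_{j=\ell'}^{D-2}q_j(i)\le6\sum_{j=\ell'}^{D-1}N_j\omega_{j+1}(i)\le12K^{d+1}N_{\ell'}\omega_\ell(i),
\]
by \eqref{quota}, \eqref{calm} and $r\ge2K$. An expert lies in at most one set $U_{\ell',i}$ and at most one set $A_{\ell',i}$. Hence the positive terms of the recorded functions contribute at most $12K\sum_d\kappa_d(\beta K)^d\le1/2$ to $G_{\ell'}$, and the negative terms at most $12K$ in modulus. All of them vanish outside $V_{\ell'}$.
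\end{proof}

\section{Polynomial time bound for the sector search}\label{sec:analysis}
\subsection{Tracking the hidden measures}
Consider a pass in which no query is accepted, and set
\[
W=\sum_{\ell}\frac{\Av v_\ell}{B_\ell}.
\]

\begin{lemma}\label{track}
We have $\displaystyle\sum_\ell B_\ell^{-1}\Av\ip{\nu_\ell}{G_\ell}\le\ip{\nu_0}{H}+\frac{1+W}{128}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{stable}, $\nu_{j+1}=\phi_j^\star\nu_j$ for a function $\phi_j^\star$ with values in $[0,C]$. Both $\phi_j^\star$ and $\nu_j$ are constant on $j$-blocks. Telescoping the product gives
\begin{equation}\label{telescope}
\ip{\nu_\ell}{G_\ell}-\ip{\nu_0}{\rho_\ell G_\ell}=\sum_{j<\ell}\ip{\nu_j}{(\phi_j^\star-\phi_{\ell,j})\psi_{\ell,j}} .
\end{equation}
Fix $j<\ell$, put $d=\ell-j$, and fix an expert. The update \eqref{ogd} decreases $(\phi_j^\star-\phi_{\ell,j})^2$ by at least $2\eta^d(\phi_j^\star-\phi_{\ell,j})\psi_{\ell,j}-\eta^{2d}\psi_{\ell,j}^2$. Summing over the $r^d=\eta^{-2d}$ blocks of level $\ell$ inside a $j$-block,
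\[
\sum(\phi_j^\star-\phi_{\ell,j})\psi_{\ell,j}\le\frac{(\phi_j^\star-1)^2}{2\eta^d}+\frac{\eta^d}2\sum\psi_{\ell,j}^2 .
\]
We integrate this against $\nu_j$, using
\[
\ip{\nu_j}{(\phi_j^\star-1)^2}\le C\Delta_j,\qquad|\psi_{\ell,j}|\le C^d1_{V_\ell},\qquad\nu_j(V_\ell)\le v_\ell+\sum_{j\le j'<\ell}\Delta_{j'} .
\]
It follows that the average of the $j$th term of \eqref{telescope}, divided by $B_\ell$, is at most
\[
\Big(\frac{\eta C^2}\beta\Big)^d\Big(\frac{\Av v_\ell}{B_\ell}+\sum_{\ell-d\le j'<\ell}\frac{\Av\Delta_{j'}}{B_{j'}}\Big).
\]
Since $\sigma=\beta/2$, Lemma~\ref{stable} gives $\sum_j\Av\Delta_j/B_j\le C(1+2W)$. The sum over $\ell$ and $d$ is therefore at most $3C(1+W)\sum_{d\ge1}d(\eta C^2/\beta)^d$. We conclude by \eqref{const2}.
\end{proof}

\begin{proposition}\label{gain}
In a pass with no accepted query, $\ip{\nu_0-w}H\ge1/16$.
\end{proposition}
\begin{proof}
Let $p$ be the proportion of rounds that are not skipped. By Lemma~\ref{valid}(a),
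\[
W\ge(1-p)\beta^{-D}/15\ge16(1-p)D .
\]
By \eqref{defG} and the first inequality in \eqref{betineq}, the left-hand side in Lemma~\ref{track} is at least $W/64$. Thus
\[
\ip{\nu_0}H\ge\frac{W-1}{128}\ge\frac{(1-p)D}8-\frac1{128}.
\]
By Lemma~\ref{good}, the second inequality in \eqref{betineq}, and $w_\ell(V_\ell)\le2B_\ell$,
\[
\ip wH=\sum_\ell\frac{\Av\ip{w_\ell}{G_\ell}}{B_\ell}\le\frac D{32}-\frac{pD}8 .
\]
Subtracting gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{th-sector}}\label{subsec:impl}
\emph{Number of queries.} The measure $\nu_0$ depends only on $x^\star$, and $\|\nu_0\|\le2$. The relative entropy
\[
\ip{\nu_0}{\log(d\nu_0/dw)}-\|\nu_0\|+\|w\|
\]
is nonnegative, and is initially $O(\log(DR))$. Put $\theta=1/(64\Lambda^2)$. As $\log(1+u)\ge u-u^2$ for $|u|\le1/2$, Proposition~\ref{gain} shows that a complete pass decreases this entropy by at least $\theta/16-2\theta^2\Lambda^2=\theta/32$. So a query is accepted within $O(\Lambda^2\log(DR))$ passes. Both $\Lambda$ and $r^D$ are $n^{O(1)}$.

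\smallskip\noindent\emph{Representation.} Fix $h$ and the $k+1$ coordinates of an expert; there are $(D+1)n^{k+1}$ choices. The remaining parameters range over the cube $[0,R+1]^{k+1}$, whose dimension is constant. There, the sets $A_{\ell,i}$ and $U_{\ell,i}$ of a block are cut out by $O(k^2)$ hyperplanes. All the functions and densities of the algorithm are constant on the cells of the arrangement of the hyperplanes met so far. The number of cells is polynomial. In fixed dimension, the cells and the integrals of affine functions over them are computed exactly in polynomial time.

The stored values have polynomial length. Indeed, the quotas are powers of two in $[12^{-D},1]$, so all the $G_\ell$ have a common denominator of length $O(D)$. By descending induction on $j$ in \eqref{ogd}, the $\phi_{\ell,j}$ have a common denominator of length $O(D2^D)$, and so does $H$. Each pass thus adds polynomially many bits to the values of the density of $w$, and at most doubles them. These bounds do not depend on the prices.

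\smallskip\noindent\emph{Prices.} On $[-1,R+2]^n$, consider the convex function
\[
\Phi(y)=\int_{h<\ell}\max\Big(0,\ \max_q(b_q-y_{j_q})-\tau(\pi,h)\Big)\,dw_\ell+\tfrac32B_\ell\sum_i\omega_\ell(i)y_i ,
\]
where $\iota_q=(j_q,b_q)$. At $y=y^\ell$, we have $\partial_i\Phi=\frac32B_\ell\omega_\ell(i)-w_\ell(A_{\ell,i})$. The a priori bound on the density of $w_\ell$ gives a Lipschitz constant $L\ge1$ for $\nabla\Phi$, with $\log L$ polynomial. Put $\gamma=B_\ell12^{-D}/2$.

If the first condition of \eqref{prices} fails, then $\partial_i\Phi<-\gamma$, and $y_i\le R+1$ because thresholds are nonnegative. If the second fails, then $\partial_i\Phi>\gamma$ and $y_i\ge0$. In either case, moving $y_i$ by $\gamma/L$ stays in the cube and lowers $\Phi$ by at least $\gamma^2/(2L)$. Hence every $\gamma^2/(4L)$-minimizer of $\Phi$ satisfies \eqref{prices}. We can evaluate $\Phi$ exactly at rational points. So the ellipsoid method \cite[\S4.3]{GLS} finds such a minimizer in polynomial time, on a dyadic grid of polynomial bit length fixed in advance. \qed

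\section{Cutting planes in logarithmic scale}\label{sec:cut}
\begin{proof}[Proof of Theorem~\ref{th-cut}]
Put $z_0^\star=1$ and $x_i^\star=R+\log_2z_i^\star\in[0,2R]$ for $0\le i\le n$. It suffices to simulate the oracle of Theorem~\ref{th-sector} for this vector. Given a query $x$, compute $s_i=2^{\lfloor x_i\rfloor}$ by repeated squaring. Let $q_i=z_i^\star/s_i$ and $L=4(n+1)$.

For $\zeta\in[1,L]^{n+1}$, query the point $z$ with entries $z_i=s_i\zeta_i/(s_0\zeta_0)$. If it is accepted, we are done. Otherwise, normalize the cut so that $\alpha(z)=-1$, and put $g_i=\alpha_is_i/(s_0\zeta_0)$ for $0\le i\le n$. By \eqref{deepcut},
\[
\ip g\zeta=-1,\qquad\ip gq\ge0,\qquad\|g\|\le\sum_i|g_i|\zeta_i\le3/\varrho .
\]
Starting from $\zeta=\1$, replace $\zeta$ by the projection of $\zeta+\theta g$ on the cube, where $\theta=\varrho^2/9$. Repeat this $T$ times, where $T$ is the least integer exceeding $(n+1)L^2/\theta$. Let $\bar g$ be the sum of the vectors $g$ obtained. As in the proof of Lemma~\ref{track}, every $\zeta'$ in the cube satisfies
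\[
\ip{\bar g}{\zeta'}\le-T+\frac{(n+1)L^2}{2\theta}+\frac T2<0 .
\]
In terms of positive and negative parts, this says $L\sum_j\bar g_j^+<\sum_j\bar g_j^-$. Let $i$ maximize $\bar g_i^-$. Since $\ip{\bar g}q\ge0$,
\[
\bar g_i^-q_i\le\Big(\sum_j\bar g_j^+\Big)\max_jq_j\le\tfrac14\,\bar g_i^-\max_jq_j .
\]
Now $x_j^\star-x_j-R$ lies between $\log_2q_j-1$ and $\log_2q_j$. Hence $i$ satisfies \eqref{label}.
\end{proof}

Note that all the queries satisfy $|\log z_i|=O(R+\log n)$.

\section{Computing a deep cut}\label{sec:local}
Consider the convex program
\begin{equation}\label{prog}
\text{minimize }c^\top p\quad\text{over }p\in\Rpp^n,\quad\text{subject to}\quad g_i(p):=\gamma_i\frac{u_i(p)^2}{p_{j(i)}}+l_i(p)\le0,\quad i\in[m].
\end{equation}
Here $u_i,l_i$ are affine, $\gamma_i\ge0$ and $j(i)\in[n]$. Let $N=n+m$. For $z=(p,\lambda)\in\Rpp^N$, set
\[
\Psi(z)=\Big(c+\sum_i\lambda_i\nabla g_i(p),\ -g(p)\Big).
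\]
In this section, we assume that a point $z^\star\in\Rpp^N$ satisfies $z_i^\star\Psi_i(z^\star)=\varepsilon$ for all $i$, where $\varepsilon>0$ is known. We look for a deep cut at a given point $z^0$.

Let $\circ$ be the entrywise product. The map $z\mapsto z^0\circ\Psi(z^0\circ z)$ arises from another program of the form \eqref{prog}. This rescaling preserves the products $z_i\Psi_i(z)$ and the depth of cuts. So we assume that $z^0=\1$, and work in the Euclidean ball $\cB$ of center $\1$ and radius $1/2$. The constants in $O(\cdot)$ are absolute. We set $\rho=c_0/N$, where $c_0>0$ is a sufficiently small rational constant.

\begin{proposition}\label{local}
Let $T$ be an integer such that $\varepsilon$, $\|\Psi(\1)-\varepsilon\1\|$ and $\sup_{\cB}\|\Psi'\|$ are at most $\rho^22^T\varepsilon$. In $(N\log T)^{O(1)}$ arithmetic operations, one can compute either a $\rho/(9N)$-deep cut at $\1$, or a point $z\in\cB$ with $\varepsilon/2\le z_i\Psi_i(z)\le2\varepsilon$ for all $i$.
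\end{proposition}

To prove this proposition, we need several lemmas. Put $\xi_i(p)=\sqrt{\gamma_i}\,u_i(p)/p_{j(i)}$; these quantities appear only in the analysis. For a vector $e\in\R^N$, write $\bar e_i=e_{j(i)}$, and let $d\xi_i[e]$ be the derivative of $\xi_i$ at $z$ in the direction $e$.

\subsection{Monotonicity and Newton's method}
\begin{lemma}\label{identities}
Let $z,z'\in\Rpp^N$ and $\delta_i=\xi_i(p')-\xi_i(p)$. Then $\bar p_i\,d\xi_i[z'-z]=\bar p_i'\delta_i$, and
\begin{align}
\ip{\Psi(z')-\Psi(z)}{z'-z}&=Q(z,z'):=\sum_i(\lambda_i\bar p_i'+\lambda_i'\bar p_i)\delta_i^2,\label{mono}\\
\ip{\Psi'(z)e}e&=2\sum_i\lambda_i\bar p_i\,d\xi_i[e]^2 .\label{jac}
\end{align}
The remainder $\mathrm{Rem}=\Psi(z')-\Psi(z)-\Psi'(z)(z'-z)$ satisfies
\begin{equation}\label{rem}
\ip{\mathrm{Rem}}e=\sum_i\Big(2(\lambda_i'\bar p_i-\lambda_i\bar p_i')\delta_i\,d\xi_i[e]-(\lambda_i'\bar e_i+\bar p_i'e_{n+i})\delta_i^2\Big).
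\end{equation}
\end{lemma}
\begin{proof}
We have $\bar p_i\,d\xi_i[e]=\sqrt{\gamma_i}\,du_i[e]-\xi_i\bar e_i$, which gives the first identity. Also, $dg_i(p)[e]=2\xi_i\sqrt{\gamma_i}\,du_i[e]-\xi_i^2\bar e_i+dl_i[e]$. Hence
\begin{gather*}
g_i(p')-g_i(p)-dg_i(p)[p'-p]=\bar p_i'\delta_i^2,\qquad d^2g_i(p)[e,e']=2\bar p_i\,d\xi_i[e]\,d\xi_i[e'],\\
dg_i(p')[e]-dg_i(p)[e]=2\delta_i\bar p_i\,d\xi_i[e]-\delta_i^2\bar e_i .
\end{gather*}
Substituting these in the definition of $\Psi$ yields the other three identities.
\end{proof}

On $\cB$, we have $Q(z,z')\ge\frac12\|\xi(p)-\xi(p')\|^2$. For $\mu>0$, define a distance by
\[
E_\mu(z,z')^2=\|z-z'\|^2+\|\xi(p)-\xi(p')\|^2/\mu .
\]

\begin{lemma}\label{newton}
Let $F(z)=\Psi(z)+\mu z-b$ vanish at $z'$, with $\|z'-\1\|\le1/4$. If $E=E_\mu(z,z')$ is less than a small absolute constant, then the Newton iterate $z^+=z-F'(z)^{-1}F(z)$ satisfies $E_\mu(z^+,z')=O(E^2)$.
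\end{lemma}
\begin{proof}
Put $|e|^2=\|e\|^2+\|d\xi[e]\|^2/\mu$. By \eqref{jac}, $\ip{F'(z)e}e\ge\mu|e|^2/2$, so $F'(z)$ is invertible. Take $e=z^+-z'$. Then $F'(z)e=\mathrm{Rem}$, and \eqref{rem} gives $\ip{\mathrm{Rem}}e=O(\mu E^2|e|)$. Thus $|e|=O(E^2)$. Finally, the first identity of Lemma~\ref{identities}, applied to $z^+$ and to $z'$, gives
\[
\bar p_i^+\big(\xi_i(p^+)-\xi_i(p')\big)=\bar p_i\,d\xi_i[e]-\bar e_i\delta_i .
\]
Hence $\|\xi(p^+)-\xi(p')\|=O(\sqrt\mu\,E^2)$.
\end{proof}

\subsection{The regularized path}
For integers $0\le t\le T$, set
\[
\mu_t=2^{T-t}\varepsilon,\qquad F_t(z)=\Psi(z)-\varepsilon\1+\mu_t(z-\1).
\]
The map $F_t$ is continuous and strongly monotone. So there is a unique $z^{(t)}=\1+h_t\in\cB$ such that $\ip{F_t(z^{(t)})}{z-z^{(t)}}\ge0$ for all $z\in\cB$. Let $\xi^{(t)}$ be the value of $\xi$ there. By \eqref{mono}, every $z\in\cB$ satisfies
\[
\mu_t\|z-z^{(t)}\|^2+Q(z,z^{(t)})\le\|F_t(z)\|\,\|z-z^{(t)}\| ,
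\]
and therefore
\begin{equation}\label{resid}
\|z-z^{(t)}\|\le\|F_t(z)\|/\mu_t,\qquad\|\xi(p)-\xi^{(t)}\|^2\le2\|F_t(z)\|^2/\mu_t .
\end{equation}
In particular, $\|h_0\|\le\rho^2$. Adding the inequalities that define $z^{(s)}$ and $z^{(t)}$, for $s<t$, we get
\begin{equation}\label{path}
Q(z^{(s)},z^{(t)})+\mu_t\|h_t-h_s\|^2\le(\mu_s-\mu_t)\ip{h_s}{h_t-h_s},
\end{equation}
with equality if both points are interior to $\cB$. Hence $\|h_t\|$ is nondecreasing, and
\begin{equation}\label{move}
\|h_{t+1}-h_t\|\le\|h_t\|,\qquad\|\xi^{(s)}-\xi^{(t)}\|^2\le2\mu_s\|h_s\|\,\|h_t-h_s\|\le\mu_s .
\end{equation}
Let $t_*$ be the first $t$ with $\|h_t\|\ge2\rho$, or $t_*=T$ if there is none. For $t\le t_*$ we have $\|h_t\|\le4\rho$, and so $F_t(z^{(t)})=0$.

The next lemma shows that, at any given scale, the path moves only a few times.

\begin{lemma}\label{few}
Let $\tau\ge1$. Consider intervals $[s,t]\subset[0,t_*-\tau]$ with integer endpoints, of length at least $\tau$, and at mutual distances at least $\tau$. At most $N$ of them satisfy $\|h_t-h_s\|\ge2^{-\tau/4}/\rho$.
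\end{lemma}
\begin{proof}
Put $\theta=2^{-\tau/2}$, and suppose that $s+\tau\le t\le t_*$. In the expression for $Q(z^{(s)},z^{(t)})$, replace $\xi^{(t)}$ by $\xi^{(t_*)}$. By \eqref{move}, the error is $O(\sqrt{\mu_s\mu_t})$. The result has the form $\mu_s\ip{q_s}{z^{(t)}}$, where $q_s$ is a nonnegative vector independent of $t$. The equality case of \eqref{path} now gives
\begin{equation}\label{star}
\ip{h_s}{h_t-h_s}=\ip{q_s}{z^{(t)}}+O(\theta).
\end{equation}
Subtracting two instances of this,
\begin{equation}\label{orth}
\ip{h_s-q_s}{h_{t''}-h_{t'}}=O(\theta)\qquad\text{for }t',t''\in[s+\tau,t_*].
\end{equation}

Let $[s,t]$ be one of the intervals, and let $e=h_t-h_s$. Since $\ip{q_s}{z^{(t)}}\ge\|q_s\|/2$, \eqref{star} shows that $\|q_s\|=O(\rho\|e\|+\theta)$. Next, by \eqref{star} for the pair $(t,t_*)$ and by \eqref{orth},
\[
\tfrac12\|q_t\|\le\ip{h_t}{h_{t_*}-h_t}+O(\theta)=\ip{e+q_s}{h_{t_*}-h_t}+O(\theta)=O(\rho\|e\|+\theta).
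\]
Let $e'$ be the displacement on a later interval. Applying \eqref{orth} at $s$ and at $t$,
\[
\ip e{e'}=\ip{q_t-q_s}{e'}+O(\theta)=O(\rho\|e\|\|e'\|+\theta).
\]
If both displacements have norm at least $\sqrt\theta/\rho$, the cosine of their angle is $O(\rho)$. For $c_0$ small, it is less than $1/N$ in modulus. If there were $N+1$ such vectors, their normalized Gram matrix would be strictly diagonally dominant, which is impossible in $\R^N$.
\end{proof}

\subsection{Proof of Proposition~\ref{local}}
Call $z\in\cB$ \emph{$t$-accurate} if $\|F_t(z)\|\le\rho^2\varepsilon$. This can be tested exactly. Suppose that $t\le t_*$ and $E_{\mu_t}(z,z^{(t)})=O(\sqrt\rho)$. By Lemma~\ref{newton}, $O(\log T)$ Newton steps for $F_t$ reduce this distance below $2^{-2T-1}$. By the choice of $T$, the resulting point is $t$-accurate. By \eqref{resid}, this applies to $t=0$ and $z=\1$.

\smallskip\noindent\emph{The iteration.} Let $z$ be $t$-accurate. We stop if $\|z-\1\|\ge\rho$ or $t=T$. Otherwise, for every $s\in\{1,2,4,\dots\}$ with $t+s\le T$, we run $O(\log T)$ Newton steps for $F_{t+s}$ from $z$, abandoning any run that leaves $\cB$. We keep the largest $s$ that produces a $(t+s)$-accurate point, and continue from this point.

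By \eqref{resid} and the monotonicity of $\|h_t\|$, the iteration stops as soon as $t\ge t_*$. By \eqref{resid} and \eqref{move}, for $t+s\le t_*$ we have
\[
E_{\mu_{t+s}}(z,z^{(t+s)})^2=O\big(\rho^2+\rho2^s\|h_{t+s}-h_t\|\big).
\]
So the step $s$ succeeds if $t+s\le t_*$ and $\|h_{t+s}-h_t\|\le2^{-s}$. In particular, $s=1$ always succeeds.

\smallskip\noindent\emph{Number of iterations.} Fix $s$, and consider the iterations that keep this step. Their starting times $t<t_*$ are at least $s$ apart. Put $L=12+4\lceil\log_2(1/\rho)\rceil$ and $\tau=Ls$. All but $2L+2$ of these iterations satisfy $t+2s+2\tau\le t_*$. For those, the step $2s$ has failed, so $\|h_{t+2s}-h_t\|>2^{-2s}$. Hence the displacement on one of the intervals
\[
[t,\ t+2s+\tau],\qquad[t+2s,\ t+2s+\tau]
\]
is at least $2^{-2s-1}\ge2^{-\tau/4}/\rho$. Retaining one iteration out of $2L+2$, we obtain intervals as in Lemma~\ref{few}. So each $s$ is kept $O(NL)$ times, and there are $O(NL\log T)$ iterations.

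\smallskip\noindent\emph{The output.} Let $z=\1+h$ be the final point, and put $e=(\varepsilon\1-\Psi(z))/\mu_t$, so that $\|e-h\|\le\rho^2$. If $\|h\|<\rho$, then $t=T$ and $z_i\Psi_i(z)=\varepsilon(1+h_i)(1-e_i)\in[\varepsilon/2,2\varepsilon]$.

Suppose that $\|h\|\ge\rho$. By \eqref{mono},
\[
0\le\ip{\Psi(z)-\Psi(z^\star)}{z-z^\star}=\mu_t\ip e{z^\star-z}+\varepsilon\sum_i(1-1/z_i^\star)(z_i-z_i^\star).
\]
The $i$th term of the sum is at most $(\sqrt{z_i}-1)^2\le h_i^2/2$. As $\varepsilon\le\mu_t$, the function $\alpha(\zeta)=\ip e{\zeta-z}+\|h\|^2/2$ satisfies $\alpha(z^\star)\ge0$. Moreover, $\alpha(\1)\le-\|h\|^2/4$ and $\sum_i|e_i|\le2\sqrt N\|h\|$. So $\alpha$ is a $\rho/(9N)$-deep cut at $\1$. \qed

\section{Approximation with doubly logarithmic complexity}\label{sec:approx}
\begin{theorem}\label{th-prog}
Let $R\ge2$ be an integer. Assume that the coefficients of \eqref{prog} have modulus at most $2^R$, and that its feasible set lies in $(0,2^R]^n$. Assume that some $p^0$ satisfies $p_j^0\ge2^{-R}$ and $g_i(p^0)\le-2^{-R}$ for all $i,j$. Then a feasible point whose value is within $2^{-R}$ of the infimum can be computed in $(N\log R)^{O(1)}$ arithmetic operations.
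\end{theorem}
\begin{proof}
Put $\varepsilon=2^{-R}/(2N)$. The function $c^\top p-\varepsilon\sum_j\log p_j-\varepsilon\sum_i\log(-g_i(p))$ has a minimizer $p^\star$. With $\lambda_i^\star=-\varepsilon/g_i(p^\star)$, the point $z^\star=(p^\star,\lambda^\star)$ satisfies $z^\star\circ\Psi(z^\star)=\varepsilon\1$. The convexity of $p\mapsto c^\top p+\sum_i\lambda_i^\star g_i(p)$ gives
\[
\sum_j\frac{p_j^0}{p_j^\star}+\sum_i\frac{g_i(p^0)}{g_i(p^\star)}\le N+\frac{c^\top(p^0-p^\star)}\varepsilon .
\]
This bounds $p_j^\star$ and $-g_i(p^\star)$ from below, and the assumptions bound them from above. So $|\log z_i^\star|=O(R+\log N)$.

We apply Theorem~\ref{th-cut}, answering each query by Proposition~\ref{local} after rescaling. The bound on the queries allows $T=O(R+\log N)$. A query is accepted when the proposition returns a point $z=(p,\lambda)$ rather than a cut. Then $\Psi(z)>0$, so $p$ is feasible. By convexity, every feasible $p'$ satisfies
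\[
c^\top p'\ge c^\top p'+\sum_i\lambda_ig_i(p')\ge c^\top p-\ip z{\Psi(z)}\ge c^\top p-2N\varepsilon .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th-approx}(b)}
Put $M=2^R$ and $M_1=sM^2$. Take as positive variables the numbers $x_i+M$, $t$, $r_j$ and $v_{jk}$. Minimize $t$ subject to $x_i\le M$, $t\le8M_1$, and
\[
\frac{(A_jx+b_j)_k^2}{r_j}\le v_{jk},\qquad\sum_kv_{jk}\le r_j\le c_j^\top x+d_j+t-3M_1 .
\]
This has the form \eqref{prog}, and all the variables are at most $8M_1$. Feasible points satisfy $\varphi(x)\le t-3M_1$. Since $|\varphi|\le2M_1$ on the cube, the infimum of $t-3M_1$ is the minimum of $\varphi$. At the point $x=0$, $t=7M_1$, $r_j=2M_1$, $v_{jk}=M^2$, all the variables and slacks are at least $1$. So Theorem~\ref{th-prog} applies, with a parameter $O(R+P+\log s)$. \qed

\subsection{Proof of Theorem~\ref{th-approx}(a)}
Let $\cA=\bigcup_j\cA_j$. Choose an integer $S$ exceeding a large absolute constant, as well as $P$, $R$, $\log|\cA|$, and all the numbers $R\|a\|_1$ and $|\log f_{a,j}|$. We may take $\log S=O(\langle f\rangle+\log R+\log P)$. Put $Y=16^S$.

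We first approximate the logarithm. For $y>0$, consider the iteration
\begin{equation}\label{agm}
\alpha_0=1,\quad\beta_0=Y^{-3}y,\qquad\alpha_{i+1}=\frac{\alpha_i+\beta_i}2,\quad\beta_{i+1}=\sqrt{\alpha_i\beta_i}.
\end{equation}
We use three classical facts \cite{Bre}, \cite[Chapters 1, 2 and 7]{BB}. For $\beta_0\le1$, the common limit $\beta_\infty$ satisfies $\pi/(2\beta_\infty)=\log(4/\beta_0)+O(\beta_0)$. For $\beta_0\in[Y^{-4},1]$, this limit is reached with relative error $Y^{-2}$ after $J=O(\log S)$ steps. Finally, rational $Y^{-2}$-approximations $c_1$ of $\log(4Y^3)$ and $c_2$ of $\pi/2$ can be computed in $(\log S)^{O(1)}$ arithmetic operations. Hence the increasing function $\mathcal L(y)=c_1-c_2/\beta_J$ satisfies
\begin{equation}\label{logapprox}
|\mathcal L(y)-\log y|\le1/Y\qquad\text{for }y\in[1/Y,Y].
\end{equation}
By monotonicity, $u\le\mathcal L(y)$ holds if and only if there are positive $\alpha_i,\beta_i$, $i\in[J]$, with
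\[
\alpha_{i+1}\le\frac{\alpha_i+\beta_i}2,\qquad\frac{\beta_{i+1}^2}{\beta_i}\le\alpha_i\quad(0\le i<J),\qquad u+\frac{c_2}{\beta_J}\le c_1 .
\]
These constraints have the form required in \eqref{prog}.

Now take as positive variables $x_i+R$, $t$, and $y_a$ for $a\in\cA$, together with a copy of the $\alpha_i,\beta_i$ for each $a$. Minimize $t$ subject to
\[
x_i\le R,\qquad y_a\le Y,\qquad a^\top x\le\mathcal L(y_a),\qquad\sum_{a\in\cA_j}f_{a,j}y_a\le t\le Y^2 .
\]
On the feasible set, all the variables are at most $Y^2$. To get an interior point, take $x=0$, $y_a=Y/2$, $t=3Y^2/4$, and multiply the exact values of $\alpha_i,\beta_i$ in \eqref{agm} by $(1-1/Y)^i$. These exact values are at least $Y^{-2}/2$, and the perturbation changes $c_2/\beta_J$ by $O(JS/Y)$. So all the variables and slacks are at least $Y^{-O(1)}$. Theorem~\ref{th-prog}, with a parameter $O(S)$, provides a feasible point within $Y^{-2}$ of the infimum $t_{\inf}$.

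Since $|a^\top x|\le S$, feasibility forces $y_a\ge1/Y$. So \eqref{logapprox} gives $f(x)\le\log t+1/Y$ at every feasible point. Conversely, the choice $y_a=\exp(a^\top x+1/Y)$ shows that $\log t_{\inf}\le f_{\min}+1/Y$. Also, $t_{\inf}\ge e^{-2S-1}\ge1/Y$. For the computed point, both $\log t$ and $f(x)$ are therefore within $3/Y\le2^{-P}$ of $f_{\min}$. \qed

\section{Exact feasibility}\label{sec:exact}
We recall two known results. First, a language of bit strings that is decided by polynomially many arithmetic operations, with rational constants, belongs to $\mathrm P^{\PosSLP}$ \cite[Proposition~1.1]{ABKM}. The second is a consequence of quantifier elimination and of Cauchy's bound on roots.

\begin{lemma}[{See \cite[Theorem~14.16]{BPR}}]\label{gap}
Let $X\subset\R$ be defined by an existential formula with $n$ quantified variables. Suppose that its polynomials have degree at most $d\ge2$ and integer coefficients of at most $\tau$ bits. Then every nonzero boundary point $t$ of $X$ satisfies $\big|\log|t|\big|\le\tau d^{O(n)}$.
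\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th-main}]
The hardness results were recalled in the introduction, so we prove the upper bounds. Call a number \emph{moderate} if it is at most $2^{q}$, where $q$ is a fixed polynomial in the input size.

For geometric programming, rescale $x$ so that all the exponents are integers. Put $y_i=e^{x_i}$. After clearing denominators, the condition $e^{f(x)}\le t$ is a system of polynomial inequalities in $(y,t)$ of moderate degree. Apply Lemma~\ref{gap} to the set of $M\ge2$ for which some feasible point has $y\in[1/M,M]^n$. We obtain a moderate integer $R$ such that every feasible instance has a solution $x\in[-R,R]^n$.

Next apply Lemma~\ref{gap} to the set of $t$ such that $e^{f(x)}\le t$ for some $y\in[4^{-R},4^R]^n$. This is a closed half-line, and the coefficients have moderate bit length. We obtain a moderate integer $P$ such that every infeasible instance has $e^f\ge1+2^{-P}$ on $[-R,R]^n$.

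Run Theorem~\ref{th-approx}(a) with the parameters $R$ and $P+4$. The instance is feasible if and only if the output satisfies $t<1+2^{-P-1}$. As $\log R$ and $\log P$ are polynomial, this takes polynomially many arithmetic operations.

For second-order cone programming, the condition $\varphi(x)\le t$ is described by polynomials of degree two. The same argument gives moderate $R$ and $P$, with $2^R$ bounding the data, such that the minimum of $\varphi$ on $[-2^R,2^R]^n$ is nonpositive for feasible instances and at least $2^{-P}$ otherwise. We compute a $2^{-P-1}$-minimizer $x$ by Theorem~\ref{th-approx}(b), and test whether $\varphi(x)<2^{-P}$ by squaring.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-opt}]
Theorem~\ref{th-main} decides whether $v=+\infty$. If $v$ is finite, then $e^v$ is a boundary point of a set as in Lemma~\ref{gap}, so $|v|$ is moderate. For a rational $\theta$, the constraint $f_0(x)\le\theta\log2$ can be written in the form \eqref{deff}. Indeed, add a variable $x_0$, and require $\pm(x_0-\log2)\le0$ and $f_0(x)-\theta x_0\le0$. One such feasibility test detects whether $v=-\infty$. Otherwise, a bisection on $\theta$ approximates $v$ with polynomially many tests, each of polynomial size.
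\end{proof}

\end{document}
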